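# Block-diagonalization without a spectral gap: an absolutely stable gapless phase of quantum lattice systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge1$ we construct a translation-invariant nearest-neighbour Hamiltonian for finite-dimensional spins that no weak short-range perturbation can make gapped. The perturbation need not be translation invariant or respect any symmetry. Every ground state of every such perturbed Hamiltonian has energy spectrum $[0,\infty)$. In particular, gapped Hamiltonians are not dense.

The proof has two parts. The first is a frustration-free Hamiltonian that simulates an encoded Hamiltonian of its own kind on a larger scale, using a quantum superposition of tilings of the lattice. The second is an iterative block-diagonalization that converges without a gap. Its small denominators are controlled by counting local faults, whose number drops by a fixed factor from one scale to the next.

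## 1 Gapless quantum lattice systems, and survey of results

This paper asks whether the absence of a spectral gap can be as robust as its presence. For large classes of Hamiltonians the gap survives every weak short-range perturbation [Y, BHM, MZ]. For sums of on-site terms, Del Vecchio, Fröhlich, Pizzo and Rossi [DFPR], extending [FP], prove this by a sequence of local unitary conjugations. Gapped Hamiltonians therefore fill open sets. We show that there are also open sets, centred at translation-invariant Hamiltonians, that contain no gapped Hamiltonian.

Such phases have long been expected. Hastings and Wen [HW] argued that emergent gauge bosons stay gapless under all weak local perturbations, and further candidates were proposed in [PMN, RYX]. These arguments are not proofs. The rigorous mechanisms we know of use a symmetry, as in the Lieb–Schultz–Mattis theorem [LSM, H] and the construction of Luttinger liquids [BM], or rare regions of a random Hamiltonian [Mo]. The recent work [YL] concerns the stability of symmetry breaking in gapless magnets. We know of no earlier proof that a translation-invariant spin system stays gapless under arbitrary weak short-range perturbations.

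Several of our tools are borrowed. Self-simulation is due to Gács [G], and we use it in the fixed-point form of [DRS]; for quantum cellular automata see [DST]. We use history states [KSV] whose local marginals are hidden by a code, as in [GSY, BG], and the round-robin gates of [YTC]. Counting faults from level to level is modelled on threshold theorems [AB]. The iteration follows the pattern of [BHM, DFPR], with the Gaussian filter of [H].

### 1.1 The class of Hamiltonians

Each site of $\mathbb Z^d$ carries a copy of a finite-dimensional Hilbert space. We study Hamiltonians $H+V$, where $H$ is a translation-invariant sum of non-negative terms of finite range. The perturbation is $V=\sum_XV_X$, where $X$ runs over finite connected sets and $V_X=V_X^*$ is supported in $X$. For $\kappa>0$ put
$$\|V\|_\kappa=\sup_x\sum_{X\ni x}e^{\kappa|X|}\|V_X\|.$$
A state $\nu$ is a *ground state* if $\nu(A^*[H+V,A])\ge0$ for all local $A$. Its *energy spectrum* is the spectrum of its GNS Hamiltonian, normalized to annihilate the cyclic vector. A state is *frustration free* if it vanishes on every term of $H$.

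### 1.2 Main result

The following is proved at the end of Sect. 6.

**Theorem.** *For every $d\ge1$ there is a translation-invariant nearest-neighbour Hamiltonian $H$ on $\mathbb Z^d$, with a unique frustration-free state $\omega$, that has the following property. For every $\kappa>0$ there is $\varepsilon_\kappa>0$ such that, whenever $\|V\|_\kappa\le\varepsilon_\kappa$:*

1. *a quasi-local automorphism carries the dynamics of $H+V$ to that of $H+W$, where every term of $W$ annihilates the GNS vector of $\omega$, and $\pm W\le\frac12H$;*
2. *every ground state of $H+V$ has energy spectrum $[0,\infty)$;*
3. *for all $0<a<b$, the restriction of $H+V$ to any sufficiently large centred cube, with any boundary terms, has an eigenvalue whose distance from the ground-state energy lies in $(a,b)$.*

The on-site dimension of our model is enormous. For $d\ge2$, $H$ is a stack of chains, which $V$ may couple arbitrarily. We make no claim about the specific models of [HW, PMN, RYX].

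**Organization of the paper.** Sect. 2 lists the four properties of $H$ that we need. Sect. 3 constructs $H$, Sect. 4 counts faults, and Sect. 5 verifies the four properties. Sect. 6 contains the block-diagonalization. Facts about random tilings are proved in Appendix A.

**Notation.**

1) $I^r$ is the $r$-neighbourhood of an interval or cube $I$, and $I^{-r}$ is $I$ with a layer of width $r$ removed. The cube of radius $r$ about $x$ is $b(x,r)$.

2) $H_I$ is the sum of the terms supported in $I$, and $P_I$ is the projection onto its kernel.

3) $C$ denotes constants, independent of the level $k$ introduced below. We write $q(n)$ for a function of the form $\exp(C\log^C(2+n))$. Both may change from line to line.

## 2 Strategy of the proof

### 2.1 A substitute for the gap

We shall define an algebra $\mathfrak B$ of local operators that contains the terms of $H$, and a class of local operators, called *faults*, that contains all single-site operators. Let $\mathfrak A_F(X)$ be the span of products of generators of $\mathfrak B$ and at most $F$ faults, all supported in $X$. These spaces are closed under adjoints, and
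$$\mathfrak A_F(X)\,\mathfrak A_{G}(Y)\subseteq\mathfrak A_{F+G}(X\cup Y).$$
Every operator on $X$ lies in $\mathfrak A_{|X|}(X)$, while every function of $H_X$ lies in $\mathfrak A_0(X)$. Write $\mathfrak A_F=\bigcup_X\mathfrak A_F(X)$.

We shall prove that $H$ has a frustration-free state $\omega$ such that, for all cubes $X$:

- **(P1)** $1-P_X\le q(|X|)\,H_{X^r}$ with $r=q(|X|)$.
- **(P2)** For $A\in\mathfrak A_F(X)$ and $P=P_{X^r}$,
$$\|PAP-\omega(A)P\|\le q(F)\,|X|\,e^{-r/q(F)}\|A\|.$$
- **(P3)** For $A\in\mathfrak A_F$,
$$\operatorname{Var}(A):=\omega(A^*A)-|\omega(A)|^2\le q(F)\,\omega(A^*[H,A]).$$
- **(P4)** The infimum of $\omega(A^*[H,A])/\operatorname{Var}(A)$ over local $A$ is zero.

Property (P2) makes $\omega$ unique, and (P4) says that $H$ is gapless. By (P3), very low energies can be reached from the ground state only through very many faults. This is what makes perturbation theory converge.

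### 2.2 The hierarchy

We construct translation-invariant chains $H^{(k)}$, $k\ge k_0$, of increasing range. At low energy, the chain of level $k$ is divided into long blocks. Each block stores, in a quantum code, the state of level $k+1$ on the same interval. Neighbouring blocks merge and split by running a circuit, which also tests the terms of $H^{(k+1)}$.

A rigid array of blocks would break translation invariance, and a weak inhomogeneous field could then create domain walls in it. Our blocks are instead in a uniform superposition of all arrangements, whatever they store. The model of the theorem is built from $H^{(k_0)}$.

## 3 Construction of the Hamiltonians

Fix $k\ge k_0$, with $k_0$ large. Objects of level $k+1$ carry a prime. Put
$$L=2^{k^2},\qquad L'=2^{(k+1)^2},\qquad M=10^3L',\qquad T=L^{10},\qquad w=2\cdot10^4.$$

### 3.1 Blocks, jobs and tiles

A site is either blank, or carries a classical label and a qubit. We regard a blank site as having a qubit fixed in the state $|0\rangle$.

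A *block* is an interval $B=[a,a+\ell)$ with $M\le\ell\le4M$. Its *grid* is $\{a+iL:0\le i<\lfloor\ell/L\rfloor\}$. Its *rest word* has the label $(\ell,x-a)$ at each grid site $x$ and is blank elsewhere.

A *job* is a pair of adjacent blocks $B_1,B_2$ whose union $B=[a,a+\ell_1+\ell_2)$ is a block. It has *rows* $0,\dots,T$, which are label words on $B$:

- row $0$ consists of the rest words of $B_1$ and $B_2$;
- for $0<s<T$, row $s$ has the label $(\ell_1,\ell_2,s,x-a)$ at each grid site $x$ of $B_1$ and $B_2$;
- row $T$ is the rest word of $B$.

*Sweep* $s$ turns row $s$ into row $s+1$, one site at a time. It runs from left to right if $s$ is even, and from right to left if $s$ is odd. Each change of one site is a *step*. Thus a word of the job consists of an odd row on the left and a neighbouring even row on the right.

The *tiles* are the words of jobs, with one convention. As long as sweep $0$ has not entered $B_2$, the tile is the word on $B_1$ alone, and its steps are allowed whatever tile follows. In particular, rest words are tiles.

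A configuration is *legal* if it is a concatenation of tiles, and a finite word is legal if it occurs in such a configuration. A label identifies its block or job, its position and its row. So legality is a condition on pairs of consecutive labelled sites, which must be less than $5L$ apart, and tile boundaries can be read off locally. A site $x$ is a *defect* if the word on $b(x,10L)$ is not legal.

Legal words are *sparse*: any $L$ consecutive sites carry at most two labels. We write $\chi_I$ for the projection onto the configurations **of level $k+1$** that are sparse on $I$.

### 3.2 The terms

A *gate* is a SWAP or an operator
$$G(O_1,\dots,O_n)=1-2\prod_{i=1}^n\tfrac12(1-O_i),\qquad n\le3,$$
where the $O_i$ are Pauli matrices $\mathsf X$ or $\mathsf Z$ on distinct qubits. These include the NOT, CNOT and Toffoli gates. A *test* is a projection $\pi=\frac12(1+O)$ on one qubit, with $O=\mathsf X$ or $\mathsf Z$.

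A step at $x$ carries either a gate $g$ on the qubit at $x$ and its two grid neighbours (possibly $g=1$), or a test at $x$. In the last sweep, the steps that create or remove a labelled site carry the test $|0\rangle\langle0|$. Every other sweep has at most one non-trivial gate or test, as prescribed in Sect. 3.4.

Fix a job, a site $x$ and a parity. Consider all pairs $\eta,\tilde\eta$ of legal words on $b(x,20L)$ that are related by a step of this job at $x$, in a sweep of this parity. These pairs are disjoint. Let $U$ act on each pair as
$$(|\tilde\eta\rangle\langle\eta|+\mathrm{h.c.})\otimes g
\quad\text{or}\quad
(|\tilde\eta\rangle\langle\eta|+\mathrm{h.c.})\otimes\pi-(|\eta\rangle\langle\eta|+|\tilde\eta\rangle\langle\tilde\eta|)\otimes(1-\pi),$$
and as the identity on all other words. Then $U=U^*=U^{-1}$.

The terms of $H^{(k)}$ are the projections $\frac12(1-U)$ and, for each $x$, the projection onto "$x$ is a defect". This Hamiltonian is translation invariant and has finite range. A step preserves sparseness and the set of defects. It changes no label within $10L$ of a defect.

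The algebra $\mathfrak B$ is generated by the label projections and by the *step operators* $|\tilde\eta\rangle\langle\eta|\otimes g$ and $|\tilde\eta\rangle\langle\eta|\otimes\pi$ with their adjoints. A *fault* is any operator on at most $wL$ consecutive sites.

### 3.3 The encoding

Let $t=w+20$. Fix a CSS code with one logical qubit such that

- every non-identity Pauli operator of weight at most $t+1$ anticommutes with a stabilizer;
- the distance exceeds $t$ plus the largest weight of a stabilizer generator.

A long punctured self-dual Reed–Muller code has the first property. Using it as inner code for a large enough surface code gives both.

In a block $B=[a,a+\ell)$, place $2^k$ copies of this code on consecutive grid sites, starting with the first one after $a+M/4$. This *data zone* is much shorter than $M/4$.

A sparse basis state of level $k+1$ on $B$ is described by the ordered list of its labelled sites, with their labels and qubit values. The list has $O(k^2)$ bits. Store it in the first logical qubits, set the other logical qubits (the *workspace*) to $0$, and set the qubits outside the data zone to $0$. This defines a partial isometry $\Gamma_B$ with $\Gamma_B^*\Gamma_B=\chi_B$.

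Logical operations are carried out as follows. SWAPs bring qubits together when needed.

- The logical gate $G(\bar O_1,\bar O_2,\bar O_3)$ equals the product of the physical gates $G(O_{1,i},O_{2,j},O_{3,l})$, with $i,j,l$ running over the supports of the three logical operators. These are applied one by one. The same is done for $n<3$.
- To test a product of $\mathsf Z$'s, we collect its parity on one of its qubits by CNOTs, test that qubit, and undo the CNOTs. Products of $\mathsf X$'s are treated dually.
- To test a property of the stored bits, we compute it into the workspace, test the result, and uncompute.

### 3.4 The circuit of a job

After sweep $0$, a job runs through five stages.

- **(C1)** Separately for $B_1$ and $B_2$, it tests the stabilizer generators, the zeros in the workspace and outside the data zone, and that the stored bits are the list of a sparse state. All gates stay inside single data zones. This stage ends at a row $v$.
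- **(C2)** It does nothing for $2^k$ sweeps.
- **(C3)** It tests that the two lists together are sparse. It then rewrites them as the list for $B$ in the data zone of $B_1$, leaving logical zeros in $B_2$.
- **(C4)** For every term $h'=\frac12(1-U')$ of $H^{(k+1)}$ supported in $B^{-M/10}$, it tests $U'=1$. For this it applies $|+\rangle\langle+|\otimes1+|-\rangle\langle-|\otimes U'$, with a workspace qubit as control, tests that this qubit is still $0$, and applies the same operator again.
- **(C5)** It turns the encoded zeros of $B_2$ into physical zeros. CNOTs reduce them to $|0\rangle$'s and an even number of $|+\rangle$'s, and $G(\mathsf X,\mathsf X)G(\mathsf Z,\mathsf Z)|{++}\rangle=|00\rangle$.

Idle sweeps bring the total to $T$. No gate acts within $M/4$ of the ends of $B$.

**Lemma 3.1.** *For $k_0$ large, such circuits exist simultaneously for all $k\ge k_0$.*

*Proof.* The terms of level $k$ are specified by the answers to two kinds of queries, each of $O(k^2)$ bits. The first asks whether a sparse word on a window is legal. The second asks, given a job, a site, a parity and a sparse word, for the partner word and the gate or test.

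Let $p$ be the text of a program, intended to answer these queries. Write the circuit of level $k$ on the assumption that $p$ answers those of level $k+1$ within time $2^{k/4}$. Each classical subroutine is realized by its Cook–Levin tableau, with Toffoli gates and $O(2^{k/2})$ workspace qubits, and is uncomputed afterwards [Be].

To apply a controlled $U'$, compute the pair $\{\eta,\tilde\eta\}$, which $U'$ preserves. Move the qubits concerned to fixed positions, apply the gate or sign, exchange the two words, and undo the auxiliary operations. A control in the $\mathsf X$ basis is first copied to the workspace by $G(\mathsf X,\mathsf X)$. Stage (C4) involves $L^{4+o(1)}$ terms, so $T$ sweeps suffice.

Pad all subroutines and all sequences of SWAPs to fixed lengths. The circuit is then a fixed nest of loops. The instruction of sweep $s$ is obtained from $k$, $s$, the job and the *text* $p$ by arithmetic, without running $p$. So one algorithm $\mathcal D(p,k,\cdot)$ answers the queries of level $k$ in time polynomial in $k$ and $|p|$.

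Kleene's recursion theorem gives a program $p$ that computes $\mathcal D(p,\cdot,\cdot)$ with polynomial overhead. For large $k$ its running time at level $k+1$ is below $2^{k/4}$, so the assumption holds. $\square$

For a word $\tau$ of a job, let $\Gamma_\tau$ be $\Gamma_{B_1}\otimes\Gamma_{B_2}$ followed by all gates up to $\tau$. If $\tau$ lies beyond the test in (C3), multiply it on the right by $\chi_B$. At row $T$ this gives $\Gamma_B$. For a tile on $B_1$ alone put $\Gamma_\tau=\Gamma_{B_1}$. A step from $\tau$ to $\sigma$ then satisfies
$$g\Gamma_\tau=\Gamma_\sigma,\qquad\text{or}\qquad \pi\Gamma_\tau=\Gamma_\tau\pi'=\Gamma_\sigma\pi'=\pi\Gamma_\sigma,\quad\pi'\in\{1,\ \chi_B,\ 1-h'\}.\tag{3.1}$$
We also record the following fact.

**(V)** Conjugated back to row $0$, the tests of (C1) and (C3) commute. The product of those of (C1) is the projection onto the range of $\Gamma_{B_1}\otimes\Gamma_{B_2}$.

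Indeed, each of them is a function of the stabilizers, the logical $\mathsf Z$'s, and the $\mathsf Z$'s outside the data zones.

The next lemma is a Knill–Laflamme condition that holds at every moment of the circuit.

**Lemma 3.2.** *If $E$ acts on at most $t$ qubits of a tile $\tau$, then*
$$\Gamma_\tau^*E\,\Gamma_\tau=(c+c'\pi')\,\Gamma_\tau^*\Gamma_\tau,\qquad |c|+|c'|\le C\|E\|,$$
*with $\pi'$ as in (3.1). During (C1) and (C2) this holds for $B_1$ and $B_2$ separately, with $c'=0$.*

*Proof.* We may take $E$ to be a Pauli operator. SWAPs only move it. We may discard the qubits that are in a fixed state, including those of $B_2$ during (C5). Between logical operations the state lies in the code space, where $E$ is compressed to a scalar.

Suppose a logical gate is in progress. After exchanging $\mathsf X$ and $\mathsf Z$ on some copies of the code, its completed part is diagonal. If $E$ has a non-trivial $\mathsf X$-part, it anticommutes with a diagonal stabilizer, and its compression vanishes. Otherwise $E$ commutes with the completed part, and its compression is a scalar.

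Suppose a product of $\mathsf Z$'s is being tested. After conjugation by the CNOTs applied so far, the $\mathsf X$-part of $E$ has weight at most $t+1$. It must be trivial for the compression to be non-zero. The $\mathsf Z$-part is supported on the tested qubits and at most $t$ others. If a stabilizer generator is being tested, this set is too small to carry a logical operator. If a logical $\bar{\mathsf Z}$ is being tested, the only possible logical operator is $\bar{\mathsf Z}$, which acts as $2\pi'-1$. Products of $\mathsf X$'s are dual. $\square$

Let $\mathcal T(\Lambda)$ be the graph whose vertices are the tilings of an interval $\Lambda$ and whose edges are the steps. For $\tau\in\mathcal T(\Lambda)$, let $\Gamma_\tau$ be the tensor product over its tiles, together with the label vector $|\tau\rangle$.

If two words agree outside the support of a fault $E$, the gates between them act next to that support and can be absorbed into $E$. So Lemma 3.2 also covers faults that change labels. In particular, for $\tau,\sigma\in\mathcal T(\Lambda)$,
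$$\chi_\Lambda\Gamma_\sigma^*E\,\Gamma_\tau\chi_\Lambda=(c+c'h')\chi_\Lambda,\qquad|c|+|c'|\le C\|E\|,\tag{3.2}$$
where $h'$ is a term within distance $4M$ of $E$.

## 4 Control of the number of faults

**Theorem 4.1.** *There is $\theta<1$, independent of $k$, with the following property. If $A\in\mathfrak A_F(I)$, $\Lambda\supseteq I^M$ and $\tau,\sigma\in\mathcal T(\Lambda)$, then*
$$\Gamma_\sigma^*A\,\Gamma_\tau\in\mathfrak A'_{\lfloor\theta F\rfloor}(\Lambda).$$
*If $F=0$, this operator is a polynomial in the terms $h'$ and the projections $\chi_J$ supported in $\Lambda$.*

*Proof.* The case $F=0$ follows from (3.1). In general, extend $\tau$ to $\mathbb Z$ by rest words. Expand $A$ into products and insert label projections between all factors. It suffices to treat one of the resulting *histories*, in which the labels have definite values at each moment. These values may be illegal. We use two parameters,
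$$\mu\in[M/100,\,M/50],\qquad s_*\in[v+10,\,v+2^k-10],$$
which will be chosen to suit the history.

*Live sites.* The *core* of a block $B$ is $B^{-\mu}$. The core of a job is that of $B_1\cup B_2$. In an arbitrary configuration we use the following terms.

- A job is *present* if its core has no defect and carries a word of the job that, on the core, contains no label of row $0$ and differs from row $T$.
- A block is *present* if its core has no defect and carries either its rest word, or a word with rows at most $v+2^k$ of a job in which it is $B_1$ or $B_2$.
- A present job or block is *clean* if the qubits in its core, padded with zeros, lie in the range of its map $\Gamma$. For a block, this map includes the gates of (C1) already applied to it.
- A present job is *armed* if it passes all tests of (C1) in its core that still lie ahead. It is *jammed* if it is armed but not clean.
- A present block with labels of a job is *stuck* if the core of that job contains a defect, and the last label on the way from the block to the nearest such defect belongs to the job and has row at least $s_*$.

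By (V), cleanness and armedness are given by commuting projections. We insert these into the history as well.

A job is *live* if it is clean. A block is *live* if it is clean, not stuck, and not part of a jammed job. A *seam* is a defect-free interval of length $2\mu$ between two live cores. Let $\mathcal L\subseteq\mathbb Z$ be the union of the live cores and the seams. At the beginning and at the end of the history, $\mathcal L=\mathbb Z$.

At each moment, apply $\Gamma^*$ to the live jobs and blocks. This embeds the current space of states in
$$\mathcal J\otimes\mathcal H'_{\mathcal L},\tag{4.1}$$
where $\mathcal H'_{\mathcal L}$ is the Hilbert space of level $k+1$ on $\mathcal L$ and $\mathcal J$ contains everything else.

*Steps do not change $\mathcal L$.* Steps preserve the defects, armedness and, by (3.1), cleanness. Labels next to a defect are frozen, and rows in a defect-free stretch of a job differ by at most one. Hence a stuck block can never become live. A live block stays present unless it is part of a clean job: its rows stay at most $s_*$ if the core of its job has a defect, and at most $v$ if that job is present but not armed.

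A job can become present, or cease to be so, in two ways. One is at the end of sweep $0$. There "armed" means "clean", by (V), so the job is not jammed; and if it is clean, its core is the union of two live cores and a seam. The other is in the last sweep, where the job is exchanged for a block with the same core and the same cleanness. In neither case does $\mathcal L$ change.

By (3.1), a step acts on (4.1) as a sum of products of an operator on $\mathcal J$ and an element of $\mathfrak B'$ supported in $\mathcal L$. Here we use that the terms tested in (C4) lie in the core, and that $\chi_B$ is a sum of products of label projections.

*Critical faults.* Let a fault act on the interval $X$, and put $\hat X=X^{30L}$. Its *witnesses* are the nearest labelled sites on the two sides of $\hat X$. The label of a witness names at most three blocks. Call the fault *critical* if a witness has row within $5$ of $s_*$, or if the core of a block named by a witness has an endpoint within $10L$ of $\hat X$.

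A given fault is critical for a fraction $O(2^{-k}+L/M)$ of the pairs $(\mu,s_*)$. So for any fixed $\delta>0$ and $k_0$ large, we can choose the pair so that at most $\delta F$ faults are critical.

*A non-critical fault cannot both add sites to $\mathcal L$ and remove sites from it.* If the core of a present job or block meets $\hat X$, before or after the fault, then it contains a witness. Hence it contains all of $\hat X$. There are three cases.

(a) No such core meets $\hat X$. Since the rows of the witnesses are far from $s_*$, no block changes from stuck to not stuck or back. So the live cores are unchanged, and at most one seam appears or disappears.

(b) Such a core contains $\hat X$, and it belongs to a job with rows above $s_*$. The blocks $B_i$ that the fault can affect are, when present, stuck or part of an armed job. So the core of the job changes status as a whole or not at all, and adjacent seams change in the same direction. The same applies to a block that is part of no job.

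(c) Such a core contains $\hat X$, and it belongs to a job with rows below $s_*$. If the job is jammed before or after the fault, none of its core is live at that moment, and the claim follows. Otherwise, $\hat X$ lies in the core of $B_1$, in the core of $B_2$, or between them. The fault changes the status of only that one part, and adjacent seams change in the same direction.

Call a non-critical fault *restoring* if it enlarges $\mathcal L$, and *free* otherwise. A free fault acts through $\mathfrak B'$ on the sites that stay live. This follows from Lemma 3.2 if the core containing it stays live. Other live cores are untouched, because $\Gamma$ factorizes over $B_1$ and $B_2$ in case (c).

*Counting.* A fault changes $\mathcal L$ only within distance $5M$ of $X$. Consider
$$\Phi=\frac4M\,|\mathbb Z\setminus\mathcal L|+\#\{\text{components of }\mathbb Z\setminus\mathcal L\}.$$
Any fault raises $\Phi$ by at most an absolute constant $C_0$. A restoring fault lowers it by at least $1$. Indeed, a seam restored on its own was a component, and a restored core has length at least $0.96M$ and creates at most one new component.

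Let $F_c,F_r,F_f$ be the numbers of critical, restoring and free faults. Since $\Phi$ vanishes at both ends of the history, $F_r\le C_0(F_f+F_c)$. With $\delta=1/(2+2C_0)$ this gives $F_c+F_r\le(1-\delta)F$.

Finally, expand all operators on (4.1) in product form. When a site leaves $\mathcal L$, its state is contracted with a bra. Nothing acts on that site until it returns, so the bra can be moved forward to the critical or restoring fault that brings it back. The history is therefore a sum of products of elements of $\mathfrak B'$ and of one operator for each critical or restoring fault. Each of the latter acts on at most $11M\le wL'$ consecutive sites, so it is a fault of level $k+1$. Take $\theta=1-\delta$. $\square$

## 5 Energy estimates and the frustration-free state

### 5.1 Passing between levels

Put
$$\Gamma_\Lambda=|\mathcal T(\Lambda)|^{-1/2}\sum_{\tau\in\mathcal T(\Lambda)}\Gamma_\tau\chi_\Lambda,\qquad\mathcal R_\Lambda(A)=\Gamma_\Lambda^*A\,\Gamma_\Lambda .$$
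Let $A$ be supported in $I$, and let $\Lambda\supseteq I^r$ with $r\ge7M$. For a uniform tiling of $\Lambda$, let $\Delta$ be the union of the tiles contained in $I^{6M}$, and let $p_\Lambda$ be its law. Given $\Delta$ and the tiles outside it, the tiling of $\Delta$ is uniform, and $A$ cannot change these data. Hence
$$\mathcal R_\Lambda(A)=\chi_\Lambda\sum_\Delta p_\Lambda(\Delta)\mathcal R_\Delta(A)\,\chi_\Lambda.\tag{5.1}$$
By Lemma A.1(b), $p_\Lambda$ has a limit $p$ as $\Lambda\uparrow\mathbb Z$. The operator $\mathcal R(A)=\sum_\Delta p(\Delta)\mathcal R_\Delta(A)$ satisfies
$$\|\mathcal R_\Lambda(A)-\chi_\Lambda\mathcal R(A)\chi_\Lambda\|\le Ce^{-r/L^C}\|A\|.\tag{5.2}$$
The map $\mathcal R$ is completely contractive. By Theorem 4.1 it sends $\mathfrak A_F(I)$ into $\mathfrak A'_{\lfloor\theta F\rfloor}(I^{6M})$.

If $\nu'$ is a state of level $k+1$ with sparse labels, its *lift* is $\lim_\Lambda\nu'\circ\mathcal R_\Lambda$. The lift has legal labels. By (3.1), it vanishes on the terms in $I$ if $\nu'$ vanishes on the terms in $I^{5M}$.

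### 5.2 Comparison of energies

Let $\psi=\sum_{\tau\in\mathcal T(\Lambda)}|\tau\rangle\psi(\tau)$, where an arbitrary auxiliary tensor factor is allowed. For an edge $e$, let $h_e$ be the corresponding direct summand of its term. Put $\mathcal E(\psi)=\sum_e\|h_e\psi\|^2$.

**Lemma 5.1.** *If $|\Lambda|\ge20M$ and $\varphi=\Gamma_\Lambda^*\psi$, then*
$$\|\psi-\Gamma_\Lambda\varphi\|^2+\langle\varphi,H'_{\Lambda^{-5M}}\varphi\rangle\le L^C\mathcal E(\psi).$$

*Proof.* For an edge $e=\tau\sigma$, with $g=1$ in the case of a test,
$$\|\psi(\sigma)-g\psi(\tau)\|\le2\|h_e\psi\|,\qquad\|(1-\pi)\psi(\tau)\|\le\|h_e\psi\|.\tag{5.3}$$
So if $\psi(\tau)$ is transported along a path by the gates, it passes each test on the path up to an error $3\sum_e\|h_e\psi\|$, where the sum runs over the path. We use only paths that change $\tau$ within $20M$ of a given site. By Lemma A.1(a) they can be taken of length at most $L^C$, and each edge is used at most $L^C$ times in total.

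Every tile of $\tau$ can be led through (C1) by such a path. A word of a job is rewound. A rest block of length at least $2M$ is split. A shorter one is merged with a neighbour, after that neighbour has been rewound and, if necessary, split. By (V), $\psi(\tau)$ is therefore close to the range of $\Gamma$ on that tile.

Further paths reach the test in (C3) for a job that contains any given $L'$ consecutive sites of $\Lambda$. They also reach the test in (C4) for any given $h'$ in $\Lambda^{-5M}$. Put $f(\tau)=\chi_\Lambda\Gamma_\tau^*\psi$. Using (3.1) along these paths, the Cauchy–Schwarz inequality, and the union bound for commuting projections, we get
$$\sum_\tau\Big(\big\||\tau\rangle\psi(\tau)-\Gamma_\tau f(\tau)\big\|^2+\langle f(\tau),H'_{\Lambda^{-5M}}f(\tau)\rangle\Big)\le L^C\mathcal E(\psi).\tag{5.4}$$

Moreover $\|f(\tau)-f(\sigma)\|\le2\|h_e\psi\|$, by (3.1) and (5.3). Lemma A.1(c) then gives $\sum_\tau\|f(\tau)-\bar f\|^2\le L^C\mathcal E(\psi)$, where $\bar f$ is the mean of $f$. Since $\varphi=|\mathcal T(\Lambda)|^{1/2}\bar f$, the lemma follows from (5.4) and convexity. $\square$

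To apply this to an arbitrary vector $\psi$ and a long interval $J$, first remove the part of $\psi$ on which a defect term in $J$ is violated. Decompose the rest according to the union $\Lambda$ of the tiles contained in $J^{-M}$, and the labels outside $\Lambda$. The *components* $\psi_\alpha$ are of the form above, and
$$\Big\|\psi-\sum_\alpha\psi_\alpha\Big\|^2+\sum_\alpha\mathcal E(\psi_\alpha)\le\langle\psi,H_J\psi\rangle.\tag{5.5}$$
Operators supported in $J^{-6M}$ have no matrix elements between different components.

### 5.3 The four properties

**Theorem 5.2.** *Place a copy of $H^{(k_0)}$ on every line of $\mathbb Z^d$ parallel to the first axis. The resulting Hamiltonian has a frustration-free state satisfying (P1)–(P4).*

*Proof.* We first take $d=1$.

*Existence.* A configuration of rest blocks is annihilated by all terms supported in the interior of a block. Given $k$ and an interval $I$, take such a configuration at a level so high that $I$ lies deep inside one block. Lift it down to level $k$. The resulting state vanishes on the terms in $I$. A weak limit as $I\uparrow\mathbb Z$ is a frustration-free state $\omega_k$.

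*(P2).* Let $A\in\mathfrak A_F(I)$, and let $\psi$ be a unit vector in $\ker H_J$, where $J=I^r$. By (5.5) and Lemma 5.1, $\psi_\alpha=\Gamma_\Lambda\varphi_\alpha$, where $\varphi_\alpha$ is sparse and is annihilated by $H'_{J^{-10M}}$. By (5.2),
$$\langle\psi,A\psi\rangle=\sum_\alpha\langle\varphi_\alpha,\mathcal R(A)\varphi_\alpha\rangle+O(e^{-r/L^C}\|A\|).$$
Repeat this at the following levels. After $C\log(2+F)$ levels no fault is left. After one more, Theorem 4.1 shows that the operator acts on these vectors as a number, which depends only on $A$.

All lengths $L$ encountered are at most $q(F)$, so the total error is at most $q(F)e^{-r/q(F)}\|A\|$. This applies in particular to $\omega$, which identifies the number and proves (P2). The argument can start at any level. So each $\omega_k$ is unique and is the lift of $\omega_{k+1}$.

*(P1).* We bound $\|(1-P_I)\psi\|^2$, using (5.5) and Lemma 5.1 to replace $\psi$ by vectors $\Gamma_\Lambda\varphi$.

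Suppose first that $|I|\le wL$. By (3.2) and (5.1), on sparse vectors
$$\mathcal R_\Lambda(1-P_I)=c_0+\sum_jc_jh_j',\qquad\sum_j|c_j|\le L^C.$$
Evaluating in $\omega_{k+1}$ shows that $c_0=0$. Lemma 5.1 then gives $1-P_I\le L^CH_{I^{20M}}$.

For general $I$, note that $\Gamma_\Lambda P'_{I^{5M}}\varphi\in\ker H_I$. Hence a bound $1-P'_{I^{5M}}\le\lambda H'_J$, with $J\supseteq I^{5M}$, implies $1-P_I\le L^C(1+\lambda)H_{J^{20M}}$. At the first level where $L\ge|I|$, the enlarged interval has length at most $wL$. This takes $O(\sqrt{\log(2+|I|)})$ levels, which gives (P1).

*(P3).* Let $\lambda_k(F)$ be the best constant in (P3) at level $k$, and let $\Omega'$ be the GNS vector of $\omega_{k+1}$. For $A\in\mathfrak A_F$ and $\Lambda$ large, apply Lemma 5.1 to the defect-free part of $A\Gamma_\Lambda\Omega'$. The squared norm of the remaining part is bounded by the energy of the defect terms. Only terms near $A$ contribute to these energies.

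Here $\varphi=\mathcal R_\Lambda(A)\Omega'$ belongs to $\mathfrak A'_{\lfloor\theta F\rfloor}\Omega'$, and all terms far from $A$ annihilate it. If $F=0$, it is a multiple of $\Omega'$. Letting $\Lambda\uparrow\mathbb Z$ we obtain
$$\lambda_k(0)\le L^C,\qquad\lambda_k(F)\le L^C\big(1+\lambda_{k+1}(\lfloor\theta F\rfloor)\big).$$
Therefore $\lambda_{k_0}(F)\le\exp(C\log^3(2+F))$.

*(P4).* At level $k$, let $A$ be the projection onto the event that a fixed job shows row $5$. Its probability $p$ lies in $(0,\frac12]$. Exactly two steps leave this word, so its energy $\omega_k(A^*[H^{(k)},A])$ equals $p$, which is at most $2\operatorname{Var}(A)$.

Now let $A'$ be any local operator of level $k+1$ that commutes with the labels. Let $A$ act as $\Gamma_\tau A'\Gamma_\tau^*$ when the tiles meeting the support of $A'$ form the word $\tau$. Then $A$ is local and commutes with the labels. It satisfies $A\Gamma_\Lambda=\Gamma_\Lambda A'$, so it has the same variance as $A'$.

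Only edges that test a term $h'$ contribute to the energy of $A\Gamma_\Lambda\Omega'$. Each gives $2\|h'A'\Omega'\|^2/|\mathcal T(\Lambda)|$. A job tests $h'$ only once, so at most $|\mathcal T(\Lambda)|/(T-2)$ edges test a given $h'$. Thus the energy is at least halved at each descent. Starting from level $k$ we obtain a ratio of at most $2^{1+k_0-k}$, which proves (P4).

*The case $d>1$.* Let $\omega$ be the product state, and let a fault be a fault on one line. Properties (P1), (P3) and (P4) pass to tensor products. The proof of (P2) allows an auxiliary tensor factor, so it can be applied to one line after another. This accounts for the factor $|X|$. $\square$

## 6 Block-diagonalization and proof of the main result

From now on we use only (P1)–(P4). Let $\Omega$ be the GNS vector of $\omega$. The closure of $\mathfrak A_F\Omega$ is invariant under $e^{itH}$, because $e^{itH_X}\in\mathfrak A_0$. By (P3), on its part orthogonal to $\Omega$ the spectrum of $H$ lies above $1/q(F)$.

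**Lemma 6.1.** *Let $K=H+W$ and $W=\sum_yW_y$, where*
$$W_y=W_y^*\in\mathfrak A_F(b(y,R)),\qquad\|W_y\|\le1,\qquad W_y\Omega=0,\qquad\pm W\le\tfrac12H.$$
*Let $\ell$ be large, put $F_*=C\ell F$ and $R_*=q(\ell F)R$, and assume $R_*\le e^\ell$. Write $b=b(x,R_*)$. Then for every self-adjoint $D\in\mathfrak A_F(b(x,R))$ with $\|D\|\le1$ there is $S=-S^*\in\mathfrak A_{F_*}(b)$, with $\|S\|\le q(\ell F)$, such that*
$$Y=D-\omega(D)+[S,K]\in\mathfrak A_{F_*}(b),\qquad\|Y-P_b^\perp YP_b^\perp\|\le e^{-\ell}.$$

*Proof.* Let $n=\lceil C\ell\rceil$, and let $\gamma=1/q((n+1)F)$ be the lower bound given by (P3).

We first invert $H$. Let $O\in\mathfrak A_{(n+1)F}$ satisfy $\omega(O)=0$. Let $X$ be its support enlarged by $C\ell^2/\gamma$, and put $O(t)=e^{itH_X}Oe^{-itH_X}$. With $\rho$ the centred Gaussian density of width $C\ell/\gamma$, define
$$\mathcal I(O)=-i\int\operatorname{sgn}(t)\Big(\int_{|t|}^\infty\rho\Big)\,O(t)\,dt .$$
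This adds no faults. Also $\omega(\mathcal I(O))=0$ and $\|\mathcal I(O)\|\le C\ell\gamma^{-1}\|O\|$. Integration by parts gives $[H_X,\mathcal I(O)]=O-\int\rho(t)O(t)\,dt$. The spectral bound $\gamma$ and the Lieb–Robinson bound yield
$$\|H\mathcal I(O)\Omega-O\Omega\|\le e^{-C_1\ell^2}\|O\|,\tag{6.1}$$
where $C_1$ can be made as large as we wish.

Next we sum a Neumann series. Put
$$O_0=D-\omega(D),\qquad B_j=\mathcal I(O_j),\qquad O_{j+1}=-[W,B_j].$$
For $j\le n$ these operators lie in $\mathfrak A_{(n+1)F}$ and have norm at most $e^{C\ell^2}$. So we may assume that the errors in (6.1) are at most $e^{-\ell^2}$.

Let $u_j=\|H^{1/2}B_j\Omega\|$. Since $O_j\Omega=-WB_{j-1}\Omega$, the form bound on $W$ gives
$$u_0\le3\gamma^{-1/2},\qquad u_j\le\tfrac12u_{j-1}+\gamma^{-1/2}e^{-\ell^2},\qquad\|B_j\Omega\|\le\gamma^{-1/2}u_j .$$
At most $CR_*^d$ terms of $K$ act non-trivially on each of these vectors. Hence $B=\sum_{j<n}B_j$ satisfies
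$$\|B\Omega\|\le C/\gamma,\qquad\|KB\Omega-O_0\Omega\|\le e^{-3\ell}.$$

The norm of $B$ may be large, and we use (P2) to correct this. Let $P$ be the kernel projection for a cube that exceeds the support of $B$ by $q(\ell F)$. Applying (P2) to $B^*B$ and to $B^*$ gives
$$\|BP\|\le C/\gamma,\qquad\|PB^*\Omega\|\le e^{-\ell^2}.$$
Put $S=BP-PB^*$. Then $Y\Omega=O_0\Omega-KS\Omega$ has norm at most $2e^{-3\ell}$. Finally (P2), applied to $Y^2$ on the still larger cube $b$, gives $\|YP_b\|\le e^{-2\ell}$. $\square$

An *$m$-cluster of radius $R$ at $x$* is a connected union of $m$ cubes of radius $R$, one of which is $b(x,R)$. An interaction has *type $(R,F,\varepsilon)$* if it equals $\sum_{m\ge1}\sum_xV_{m,x}$, where $V_{m,x}$ is a sum of self-adjoint operators whose norms add up to at most $\varepsilon^m$, each lying in $\mathfrak A_{mF}(X)$ for some such cluster $X$. We ignore additive constants in interactions.

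**Theorem 6.2.** *If $\|V\|_\kappa$ is small enough, a quasi-local automorphism carries the dynamics of $H+V$ to that of $H+W$, where $W=\sum_{n,x}W_{n,x}$. Here $W_{n,x}$ is supported in $b(x,r_n)$ and annihilates $\Omega$, and*
$$\pm W_{n,x}\le\delta_nH_{b(x,r_n)},\qquad\sum_n\delta_n(2r_n+1)^d\le\tfrac12,\qquad\sum_n\delta_nr_n^p<\infty\ \text{ for all }p.\tag{6.2}$$

*Proof.* Let $\|V\|_\kappa\le e^{-\ell_0}$, and put $\ell_n=(3/2)^n\ell_0$ and $\varepsilon_n=e^{-\ell_n}$. Group the sets $X$ by their cardinality, in units of $\lceil\ell_0/\kappa\rceil$. This shows that $V$ has type $(R_0,F_0,\varepsilon_0)$ with $R_0,F_0\le C\ell_0$. Constants may now depend on $\kappa$.

Suppose that after $n$ conjugations we have reached $K+V^{(n)}$. Here $K$ is as in Lemma 6.1 with parameters $R_n,F_n$, and $V^{(n)}$ has type $(R_n,F_n,\varepsilon_n)$. Apply the lemma with $\ell=\ell_n$ to each $V_{1,x}/\varepsilon_n$. Multiply the results by $\varepsilon_n$ to obtain $S_x$ and $Y_x$. With $S=\sum_xS_x$,
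$$e^{\operatorname{ad}S}(K+V^{(n)})=K+\sum_xY_x+\sum_{m\ge2,\,x}V_{m,x}+\sum_{j\ge1}\frac{\operatorname{ad}^jS\,(V^{(n)})}{j!}+\sum_{j\ge1,\,x}\frac{\operatorname{ad}^jS\,([S_x,K])}{(j+1)!}.\tag{6.3}$$
Add the operators $W_{n,x}=P_b^\perp Y_xP_b^\perp$ to $K$, and let $V^{(n+1)}$ be the remainder. Put $R_{n+1}=20R_*$ and $F_{n+1}=3F_*$.

Since $n\le C\log\ell_n$, these recursions give $\log F_n\le C\log^2\ell_n$, and then $R_n\le q(\ell_n)$. In particular $R_*\le e^{\ell_n}$ for all $n$ if $\ell_0$ is large. By (P1), the first bound in (6.2) holds with $r_n=q(\ell_n)$ and $\delta_n=q(\ell_n)\varepsilon_n$. For $\ell_0$ large the other two bounds follow, and so do the hypotheses of Lemma 6.1 for the new $K$.

It remains to bound the remainder. The commutator of $S$ with an operator on an $m$-cluster of radius $R_*$ is a sum of at most $m(5R_*)^d$ operators on $(m+1)$-clusters. So $\operatorname{ad}^jS/j!$ multiplies its norm by at most $2^m(q(\ell_n)\varepsilon_n)^j$.

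Thus, for each $x$, the remainder is a sum over orders $o\ge2$. The operators of order $o$ live on $o$-clusters of radius $R_*$, have at most $oF_*$ faults, and have total norm at most $(q(\ell_n)\varepsilon_n)^o$. The error $Y_x-W_{n,x}$ is counted in order $2$.

Combine the orders $2m$ and $2m+1$. By walking around a spanning tree, their clusters can be covered by $m$-clusters of radius $20R_*$. Their total norm is at most $\varepsilon_n^{3m/2}$. Hence $V^{(n+1)}$ has type $(R_{n+1},F_{n+1},\varepsilon_{n+1})$.

Identity (6.3) holds for commutators with local observables, where all sums converge absolutely. Local observables are a core for the generators [BR, Sect. 6.2], so each conjugation intertwines the two dynamics. In every polynomially weighted interaction norm, the generators $S$ are summable over $n$ and $V^{(n)}$ tends to zero. The Lieb–Robinson bounds of [NSY] then give strong convergence of the composed automorphisms, of their inverses, and of the dynamics. $\square$

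**Proof of the main theorem.** Take the Hamiltonian of Theorem 5.2 and group consecutive sites on each line, so that it becomes nearest neighbour. For perturbations this only changes $\kappa$. Statement 1 is Theorem 6.2.

For statement 2, it suffices to treat a ground state $\nu$ of $K=H+W$. Such a state minimizes the energy of the terms meeting a cube $\Lambda$, among states that agree with it outside $\Lambda$ [BR, Thm. 6.2.52]. Replace $\nu$ by $\omega$ inside $\Lambda$ and use (6.2). This gives $\nu(H_\Lambda)=o(|\Lambda|)$. Hence there are sites $x_j\to\infty$ with $\nu(H_{b(x_j,j)})\to0$.

For any local $B$ with $\nu(B^*B)=1$, the state $\nu(B^*\cdot B)$ has the same property. Its translates by $-x_j$ therefore converge to the unique frustration-free state $\omega$. Along a subsequence, the translates of $W$ converge term by term to some $\tilde W$ that satisfies (6.2).

The state $\omega$ is pure, because frustration-free states form a face. So in its representation $\ker H=\mathbb C\Omega$. The operator $\tilde K=H+\tilde W$ lies between $\frac12H$ and $\frac32H$. It thus has the same kernel and, by (P4), arbitrarily small positive points $E$ in its spectrum.

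Fix such an $E$, a point $\lambda$ in the energy spectrum of $\nu$, and $\eta>0$. Choose a local $A$, and then a local $B$, such that $A\Omega$ and $B\Omega_\nu$ are unit vectors and
$$\|(\tilde K-E)A\Omega\|\le\eta,\qquad\|(K-\lambda)B\Omega_\nu\|\le\eta/\|A\|.$$
Let $A_j$ be the translate of $A$ by $x_j$. Then $\|A_jB\Omega_\nu\|\to1$, and
$$(K-\lambda-E)A_jB\Omega_\nu=([K,A_j]-EA_j)B\Omega_\nu+A_j(K-\lambda)B\Omega_\nu$$
has norm at most $2\eta+o(1)$. So $\lambda+E$ lies in the energy spectrum of $\nu$. This spectrum is a closed subset of $[0,\infty)$ that contains $0$, and $E$ is arbitrarily small. It therefore equals $[0,\infty)$.

For statement 3, suppose that a sequence of growing cubes has no excitation energy in $(a,b)$. The finite-volume dynamics converge on local observables. So a weak limit of the finite-volume ground states is a ground state of $H+V$ whose spectral measures vanish on $(a,b)$. This contradicts statement 2. $\square$

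## A Appendix

**Lemma A.1.** *Let $|\Lambda|\ge M$.*

(a) *The graph $\mathcal T(\Lambda)$ is connected. It has at most $L^C$ vertices if $|\Lambda|\le100M$.*

(b) *If $\Lambda$ and $\tilde\Lambda$ contain $I^r$, the restrictions to $I$ of their uniform tilings differ by at most $Ce^{-r/L^C}$ in total variation.*

(c) *Every function $f$ from $\mathcal T(\Lambda)$ to a Hilbert space, with mean $\bar f$, satisfies*
$$\sum_\tau\|f(\tau)-\bar f\|^2\le L^C\sum_{\text{edges }\tau\sigma}\|f(\tau)-f(\sigma)\|^2 .$$

*Proof.* (a) There are at most $L^C$ tiles up to translation, which gives the count. Every tile can be rewound to rest blocks. If $|\Lambda|<2M$ there is then a single block.

Otherwise we can make the first block have length $M$. If it has length at least $2M$, split it. If not, make the second block shorter than $2M$ by splitting, merge the two, and split again. By induction, every tiling is connected to the same one.

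(b) Let $Z(n)$ be the number of tilings of an interval of length $n\ge M$. Then $Z(n)\ge1$. Replacing the last few tiles shows that $Z(n+j)\le L^CZ(n)$ for $j\le10M$.

Suppose that a uniform tiling has a boundary at $x$, with length $n$ remaining. For $M\le j\le10M$ and $n-j\ge M$, it has a boundary at $x+j$ with conditional probability
$$Z(j)Z(n-j)/Z(n)\ge L^{-C}.$$
Hence, for any *fixed* tiling $\tau$ and a uniform tiling $\sigma$,
$$\Pr(\tau\text{ and }\sigma\text{ have no common boundary in a given interval of length }r)\le Ce^{-r/L^C}.\tag{A.1}$$
Take independent uniform tilings of $\Lambda$ and $\tilde\Lambda$. Exchanging their parts between the outermost common boundaries preserves their joint law. Together with (A.1), this proves (b).

(c) Let $\tau,\sigma$ be independent and uniform. Their common boundaries cut $\Lambda$ into segments. Let $\tau^i$ be $\tau$ with its $i$-th segment taken from $\sigma$. Exchanges of segments preserve the joint law, and their orbits are discrete cubes. The Poincaré inequality on the discrete cube gives
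$$\mathbb E\|f(\tau)-f(\sigma)\|^2\le C\,\mathbb E\sum_i\|f(\tau)-f(\tau^i)\|^2.\tag{A.2}$$

For $x$ in segment $i$, define a tiling $\tau^x$ as follows. Outside the segment it equals $\tau$. Inside, it uses the tiles of $\sigma$ to the left of $x-M$ and those of $\tau$ to the right of $x+M$, and the rest is filled with rest blocks in a fixed way. Define $\sigma^x$ in the same way, with $\tau$ and $\sigma$ exchanged.

As $x$ crosses the segment, these tilings interpolate between $\tau$ and $\tau^i$. By (a), consecutive ones are joined by at most $L^C$ steps near $x$. Let $g_x(\tau)$ be the sum of the squared differences of $f$ over the edges between tilings that agree with $\tau$ outside $b(x,20M)$. The Cauchy–Schwarz inequality bounds the right side of (A.2) by
$$L^C\sum_x\mathbb E\big[n_x\,g_x(\tau^x)\big],$$
where $n_x$ is the length of the segment containing $x$.

For fixed $x$, the map $(\tau,\sigma)\mapsto(\tau^x,\sigma^x)$ preserves the common boundaries outside $b(x,5M)$. It is therefore at most $L^C$-to-one. For the same reason, $n_x$ is at most the distance between the nearest common boundaries of $\tau^x$ and $\sigma^x$ on the two sides of $b(x,5M)$. By (A.1), the average of this distance over the second tiling is at most $L^C$, whatever the first tiling is.

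The sum is thus at most $L^C\sum_x\mathbb E\,g_x(\tau)$, in which each edge is counted at most $L^C$ times. $\square$
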